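# The failure of SCH at $\aleph_\omega$ implies weak square

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZFC that if $\aleph_\omega$ is a strong limit and $2^{\aleph_\omega}>\aleph_{\omega+1}$, then $\square^*_{\aleph_\omega}$ holds, so there is a special $\aleph_{\omega+1}$-Aronszajn tree. This answers a question of Woodin. It follows that if $\aleph_\omega$ is a strong limit, then $\aleph_{\omega+1}$ and $\aleph_{\omega+2}$ cannot both have the tree property. The same results hold at every singular strong limit cardinal of the form $\aleph_{\delta+\rho}$ with $\rho$ regular.

## 1. Introduction

The singular cardinal hypothesis (SCH) *fails at* a singular strong limit cardinal $\kappa$ if $2^\kappa>\kappa^+$. In the early 1980s Woodin asked the following (see [Ne, §1]).

> Does the failure of SCH at $\aleph_\omega$ imply that there is an $\aleph_{\omega+1}$-Aronszajn tree?

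A companion question asks whether it implies the weak square principle $\square^*_{\aleph_\omega}$. Recall that $\square^*_\kappa$ asserts the existence of a sequence $\langle\mathcal C_\alpha:\alpha<\kappa^+\text{ limit}\rangle$ such that:

- $1\le|\mathcal C_\alpha|\le\kappa$;
- every $E\in\mathcal C_\alpha$ is a club in $\alpha$ of order type at most $\kappa$;
- if $E\in\mathcal C_\alpha$ and $\gamma<\alpha$ is a limit point of $E$, then $E\cap\gamma\in\mathcal C_\gamma$.

By Jensen [Je], $\square^*_\kappa$ is equivalent to the existence of a special $\kappa^+$-Aronszajn tree.

### Previous results

The consistency results quoted here are relative to large cardinals. Magidor [Ma] showed that SCH can fail at $\aleph_\omega$. Magidor and Shelah [MS] showed that $\aleph_{\omega+1}$ can have the tree property.

At larger cardinals, the analogues of Woodin's question have negative answers. Gitik and Sharon [GS] made SCH and weak square fail together, even at $\aleph_{\omega^2}$. Neeman [Ne] obtained the failure of SCH at a large $\kappa$ together with the tree property at $\kappa^+$, and Sinapova [Si] did this for $\kappa=\aleph_{\omega^2}$. Cummings, Hayut, Magidor, Neeman, Sinapova and Unger [CH+] obtained the tree property at all regular cardinals in $[\aleph_2,\aleph_{\omega^2+3}]$ with $\aleph_{\omega^2}$ a strong limit. They record Woodin's question as still open.

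At $\aleph_\omega$ itself, the failure of SCH is consistent with the failure of $\square_{\aleph_\omega,\aleph_n}$ for all $n$ (Sinapova and Unger [SU]). It is also consistent with the reflection of all stationary subsets of $\aleph_{\omega+1}$ (Poveda, Rinot and Sinapova [PRS]). Benhamou and Sinapova [BS] proved the corresponding reflection result at $\aleph_{\omega_1}$.

In ZFC, Shelah proved that a failure of SCH yields a good scale, and even a better scale, on *some* product (see [Sh, Ch. II] and [CFM]). By [GS], such a scale does not in general imply weak square. Cummings and Foreman [CF] showed that the Gitik–Sharon model also has a scale that is not good.

### New results

We answer Woodin's question positively. For $\mu=\aleph_\delta$, write $\mu^{+i}=\aleph_{\delta+i}$.

**Theorem A.** *Let $\rho$ be an infinite regular cardinal, and let $\kappa=\mu^{+\rho}$ be a singular strong limit cardinal. If $2^\kappa>\kappa^+$, then $\square^*_\kappa$ holds. In particular, if SCH fails at $\aleph_\omega$, then there is a special $\aleph_{\omega+1}$-Aronszajn tree.*

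The theorem covers $\aleph_{\omega_1}$ and every singular cardinal below $\aleph_{\omega^2}$. So $\aleph_{\omega^2}$ is the least possible cardinal in the theorems of Gitik–Sharon and Sinapova. By [PRS], the conclusion at $\aleph_\omega$ cannot be improved to $\square_{\aleph_\omega}$.

**Corollary B.** *Let $\kappa=\mu^{+\rho}$ be a singular strong limit cardinal, with $\rho$ regular. Then there is a special Aronszajn tree on $\kappa^+$ or on $\kappa^{++}$. In particular, if $\aleph_\omega$ is a strong limit, then the tree property fails at $\aleph_{\omega+1}$ or at $\aleph_{\omega+2}$.*

Foreman and Magidor asked whether every regular cardinal above $\aleph_1$ can have the tree property (see [CH+]). By Corollary B, in such a model no singular cardinal of this form is a strong limit.

Most of the proof needs less than a strong limit, and gives the following.

**Theorem C.** *Let $\rho$ be an infinite regular cardinal and $\kappa=\mu^{+\rho}$. Suppose that $\sigma^\rho<\kappa$ for all $\sigma<\kappa$, and that $\kappa^\rho>\kappa^+$. Then every scale of length $\kappa^+$ at $\kappa$ is good. For $\kappa=\aleph_\omega$, the hypothesis says that $2^{\aleph_0}<\aleph_\omega$ and $\aleph_\omega^{\aleph_0}>\aleph_{\omega+1}$.*

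### The method

One step of the proof resembles the main device of Merimovich's version [Me, §3] of extender-based Prikry forcing. He separates the Prikry sequences from the information about which coordinates receive a point at a given step. That information is kept in a separate function $F$, which lists the active coordinates of the support. Every coordinate of the support is active almost everywhere. When a direct extension enlarges the support, the list is unchanged on the old support.

We work without forcing. Section 3 shows that a failure of SCH itself produces a record of active coordinates with these two properties, and that at each step the active coordinates carry distinct values. We can therefore pull sets of values back to sets of coordinates in a coherent way. Section 4 finds a critical size at which the pullbacks stop being small. Since $\kappa=\mu^{+\rho}$, this size is given by a sequence of successor cardinals. Section 5 uses the linear ordering of their initial segments to prove a covering theorem, from which weak square follows.

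Some ingredients have other sources. The sets $x^\beta_i$ and the recursive choice of dominating functions in Section 3 follow Shelah's constructions of free families from large products [Sh, Ch. II]. The stabilization argument there is of a kind familiar from Viale's work on covering matrices [Vi]. Section 5 was suggested by the folklore observation that the constraints on interleaved collapses in Prikry-type forcings tend to add weak square.

## 2. Conventions and the pcf input

Through Section 5 we assume:

$$\rho\text{ is infinite regular},\qquad \kappa=\mu^{+\rho},\qquad \sigma^\rho<\kappa\ \text{ for all }\sigma<\kappa,\qquad \kappa^\rho>\kappa^+. \tag{H}$$

Thus $\kappa$ is singular of cofinality $\rho$. Replacing $\mu$ by $\mu^\rho$ does not change $\mu^{+\rho}$, so we may assume that $\mu^\rho=\mu$. In particular $2^\rho\le\mu$. Put

$$\lambda=\kappa^+,\qquad \kappa_i=\mu^{+i}\quad(i<\rho).$$

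The sequence $\langle\kappa_i:i<\rho\rangle$ is increasing, continuous and cofinal in $\kappa$.

A set is *small* if it has size less than $\kappa$. By (H), a small set has fewer than $\kappa$ subsets of size at most $\rho$. "For almost all $i$" means "for all sufficiently large $i<\rho$". We write $f<^*g$ if $f(i)<g(i)$ for almost all $i$.

Let $\mathfrak a=\{\kappa_{i+1}:i<\rho\}$. This is the set of regular cardinals in $(\mu,\kappa)$, and $|\mathfrak a|<\mu$. Let $J_{<\nu}$ be the ideal of those $\mathfrak b\subseteq\mathfrak a$ with $\operatorname{pcf}(\mathfrak b)\subseteq\nu$. We use three standard theorems of Shelah ([Sh]; see [AM, §§3–5]).

- **(P1)** $\max\operatorname{pcf}(\mathfrak a)=\operatorname{cf}([\kappa]^\mu,\subseteq)$.
- **(P2)** Every subset of $\prod\mathfrak a$ of size at most $\lambda$ is bounded modulo $J_{<\lambda^+}$.
- **(P3)** $J_{<\lambda^+}$ is generated over $J_{<\lambda}$ by a single set $\mathfrak b_\lambda$.

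**Lemma 1.** *There are regular cardinals $\theta_i$ with $\kappa_i<\theta_i<\kappa$, for $i<\rho$, such that every subset of $\prod_{i<\rho}\theta_i$ of size at most $\lambda$ has a $<^*$-upper bound in this product.*

*Proof.* We have $\lambda<\kappa^\rho\le\operatorname{cf}([\kappa]^\mu,\subseteq)\cdot\mu^\rho$. So $\mathfrak a\notin J_{<\lambda^+}$ by (P1), and hence $\mathfrak b=\mathfrak a\setminus\mathfrak b_\lambda\notin J_{<\lambda^+}$.

The members of $J_{<\lambda}$ are exactly the subsets of $\mathfrak a$ that are bounded in $\kappa$. Indeed, the product of a bounded subset is small by (H). An unbounded subset carries an ultrafilter containing no bounded set, and the corresponding ultraproduct has cofinality greater than $\kappa$.

So $\mathfrak b$ is unbounded, and by (P3) its subsets in $J_{<\lambda^+}$ are exactly its bounded subsets. Let $\langle\theta_i:i<\rho\rangle$ be the increasing enumeration of $\mathfrak b$. Then $\theta_i\ge\kappa_{i+1}$, and (P2) gives the required bounds. ∎

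Fix such a sequence $\langle\theta_i:i<\rho\rangle$.

## 3. A record of active coordinates

Think of a small set $X\subseteq\lambda$ as a support, of $F_i(X)$ as the set of its coordinates that are active at step $i$, and of $t_i(\alpha)$ as the value at coordinate $\alpha$.

**Proposition 2.** *There are functions $t_i:\lambda\to\theta_i$ and sets $F_i(X)\subseteq X$, for $i<\rho$ and small $X\subseteq\lambda$, with the following properties.*

- **(F1)** *Each $\alpha\in X$ belongs to $F_i(X)$ for almost all $i$.*
- **(F2)** *If $X\subseteq X'$ are small, then $F_i(X')\cap X=F_i(X)$ for almost all $i$.*
- **(F3)** *For every $i$, the function $t_i$ is one-to-one on $F_i(X)$.*

*Proof.* For each $\beta<\lambda$ fix an injection $e_\beta:\beta\to\kappa$. Define by recursion on $\beta$

$$x^\beta_i=\bigcup\{x^\alpha_i\cup\{\alpha\}:\alpha<\beta,\ e_\beta(\alpha)<\kappa_i\}.$$

By induction, $x^\beta_i\subseteq\beta$ and $|x^\beta_i|\le\kappa_i$. If $\alpha<\beta$, then $x^\alpha_i\cup\{\alpha\}\subseteq x^\beta_i$ for almost all $i$.

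Next define $\langle t_i(\alpha):i<\rho\rangle$ by recursion on $\alpha<\lambda$. For every $\beta<\lambda$, including $\beta>\alpha$, the function $i\mapsto\sup t_i[x^\beta_i\cap\alpha]$ is already defined and belongs to $\prod_i\theta_i$. By Lemma 1, let $\langle t_i(\alpha):i<\rho\rangle$ be a $<^*$-upper bound for these $\lambda$ functions.

Put

$$R^\beta_i=\{\alpha<\lambda: t_i(\xi)<t_i(\alpha)\text{ for all }\xi\in x^\beta_i\cap\alpha\},\qquad S^\beta_i=x^\beta_i\cap R^\beta_i.$$

Then:

1. $t_i$ is strictly increasing on $S^\beta_i$.
2. If $\alpha<\beta$, then $\alpha\in S^\beta_i$ for almost all $i$.
3. If $\beta<\beta'$, then $x^\beta_i\subseteq x^{\beta'}_i$ and $R^\beta_i\supseteq R^{\beta'}_i$ for almost all $i$.

*Claim. For every small $X\subseteq\lambda$ there is $\delta(X)<\lambda$ such that, whenever $\beta,\beta'\ge\delta(X)$, we have $S^\beta_i\cap X=S^{\beta'}_i\cap X$ for almost all $i$.*

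Suppose first that $|X|\le\rho$. As $\beta$ varies, the sequence

$$s_\beta=\langle(x^\beta_i\cap X,\ R^\beta_i\cap X):i<\rho\rangle$$

takes at most $2^\rho<\lambda$ values. Choose $\delta$ such that $s_\eta=s_\delta$ for unboundedly many $\eta<\lambda$. Given $\beta>\delta$, take such an $\eta>\beta$. Applying (3) to $\delta<\beta$ and to $\beta<\eta$ shows that $s_\beta(i)=s_\delta(i)$ for almost all $i$. So $\delta(X)=\delta$ works.

Now let $X$ be any small set. Since $[X]^{\le\rho}$ is small, we can choose $\delta(X)<\lambda$ at least as large as every $\delta(Y)$ with $Y\in[X]^{\le\rho}$. Suppose that $\beta,\beta'\ge\delta(X)$, and that for unboundedly many $i$ there is a point $\alpha_i\in X\cap(S^\beta_i\mathbin\triangle S^{\beta'}_i)$. The set $Y$ of these points has size at most $\rho$, and this contradicts the choice of $\delta(Y)$. The claim is proved.

We may increase $\delta(X)$ so that $X\subseteq\delta(X)$. Define

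$$F_i(X)=S^{\delta(X)}_i\cap X.$$

Now (F1) follows from (2), and (F3) follows from (1). For (F2), take $\beta\ge\delta(X),\delta(X')$. For almost all $i$, both $F_i(X')\cap X$ and $F_i(X)$ equal $S^\beta_i\cap X$. ∎

For $u\subseteq\theta_i$, define the pullback

$$F_i(X;u)=\{\alpha\in F_i(X):t_i(\alpha)\in u\}.$$

It is monotone in $u$ and commutes with unions in $u$.

## 4. The critical size

A *thin ideal* is a family $I=\bigcup_{m<\rho}\mathcal P(Y_m)$, where $\langle Y_m:m<\rho\rangle$ is a weakly increasing sequence of small subsets of $\lambda$. Thin ideals have three elementary properties.

- **(T1)** A thin ideal is closed under subsets and under unions of fewer than $\rho$ sets. This holds because $\rho$ is regular.
- **(T2)** If $I$ is thin and $w\subseteq\lambda$ is not in $I$, then some subset of $w$ of size at most $\rho$ is not in $I$. To see this, choose a point from each $w\setminus Y_m$.
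- **(T3)** The union of at most $\kappa$ thin ideals is contained in a thin ideal. To see this, list their generating sets as $\langle y_\xi:\xi<\kappa\rangle$, padding with $\emptyset$, and put $Y_m=\bigcup\{y_\xi:\xi<\kappa_m,\ |y_\xi|\le\kappa_m\}$.

**Definition.** A *box* is a sequence $z=\langle z_i:i<\rho\rangle$ with $z_i\subseteq\theta_i$. A thin ideal $I$ *captures* $z$ if, for every small $X\subseteq\lambda$,

$$F_i(X;z_i)\in I\quad\text{for almost all }i.$$

A box is *tame* if some thin ideal captures it.

A box that is coordinatewise contained in a tame box is tame.

**Lemma 3.**

(a) *If a thin ideal $I$ does not capture $z$, then there is $X\subseteq\lambda$ with $|X|\le\rho$ such that $F_i(X;z_i)\notin I$ for unboundedly many $i$.*

(b) *The box $\langle\theta_i:i<\rho\rangle$ is not tame.*

(c) *If $|z_i|\le\mu$ for all $i$, then $z$ is tame.*

*Proof.* (a) Take a small $X'$ and an unbounded $B\subseteq\rho$ with $F_i(X';z_i)\notin I$ for all $i\in B$. By (T2), for each $i\in B$ choose $w_i\subseteq F_i(X';z_i)$ with $|w_i|\le\rho$ and $w_i\notin I$. Let $X=\bigcup_{i\in B}w_i$. By (F2), $w_i\subseteq F_i(X;z_i)$ for almost all $i\in B$.

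(b) If $I$ is thin, then $|\bigcup I|\le\kappa$. Pick $\alpha\in\lambda\setminus\bigcup I$. By (F1), $F_i(\{\alpha\};\theta_i)=\{\alpha\}\notin I$ for almost all $i$.

(c) Consider the functions $h$ whose domain is an unbounded subset of $\rho$ and which satisfy $h(i)\in z_i$ on that domain. There are at most $\mu^\rho=\mu$ of them. Say that $X$ *realizes* $h$ if $|X|\le\rho$ and $h(i)\in t_i[F_i(X)]$ for all $i\in\operatorname{dom}h$. For each $h$ that is realized, choose a set $X_h$ realizing it. Let $Y$ be the union of the sets $X_h$, so $|Y|\le\mu$.

We show that the thin ideal $\mathcal P(Y)$ captures $z$. If it does not, then (a) gives a set $X$ of size at most $\rho$, an unbounded $B\subseteq\rho$, and points

$$\alpha_i\in F_i(X;z_i)\setminus Y\qquad(i\in B).$$

The function $h(i)=t_i(\alpha_i)$ on $B$ is realized by $X$, so $X_h$ is defined. For $i\in B$ pick $\alpha'_i\in F_i(X_h)$ with $t_i(\alpha'_i)=h(i)$. By (F2), both $\alpha_i$ and $\alpha'_i$ lie in $F_i(X\cup X_h)$ for almost all $i\in B$. For such $i$, (F3) gives $\alpha_i=\alpha'_i\in Y$, a contradiction. ∎

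Call a function $g:\rho\to\rho$ *tame* if every box $z$ with $|z_i|\le\kappa_{g(i)}$ for all $i$ is tame. By Lemma 3, the constant function $0$ is tame, and the function $k$ defined by $\theta_i=\kappa_{k(i)}$ is not.

The eventual ordering of functions need not be well-founded, so we cannot simply take a least function that is not tame. The next lemma provides a substitute.

**Lemma 4.** *There is a tame function $g$ such that the function $i\mapsto g(i)+1$ is not tame.*

*Proof.* For each function $f:\rho\to\rho$ that is not tame, choose a box $z^f$ that is not tame and has $|z^f_i|\le\kappa_{f(i)}$ for all $i$. Well-order each $z^f_i$ in order type $|z^f_i|$. For $i,j<\rho$ let

$$H_{i,j}=\bigcup_{f\text{ not tame}}\{\xi\in z^f_i:\text{the position of }\xi\text{ in }z^f_i\text{ is less than }\kappa_j\}.$$

Then $|H_{i,j}|\le2^\rho\cdot\kappa_j=\kappa_j$. For fixed $i$, the sequence $\langle H_{i,j}:j<\rho\rangle$ is weakly increasing and continuous.

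For any $f:\rho\to\rho$, let $H^f$ be the box $\langle H_{i,f(i)}:i<\rho\rangle$. If $f$ is tame, then $H^f$ is tame by the bound on its size. If $f$ is not tame, then $H^f$ contains $z^f$ coordinatewise, so $H^f$ is not tame.

There are at most $2^\rho\le\mu$ functions $f$. By (T3), one thin ideal $I$ captures $H^f$ for every tame $f$. For each $f$ that is not tame, apply Lemma 3(a) to $I$ and $H^f$, obtaining a set $X^f$ of size at most $\rho$. The union $X$ of these sets is small. By (F2), for each such $f$ we have $F_i(X^f)\subseteq F_i(X)$ for almost all $i$.

Put $W_{i,j}=F_i(X;H_{i,j})$. We have shown that, for every $f:\rho\to\rho$,

$$f\text{ is tame}\iff W_{i,f(i)}\in I\text{ for almost all }i. \tag{$*$}$$

Let $B$ be the set of $i$ such that $W_{i,0}\in I$ and $W_{i,j}\notin I$ for some $j<\rho$. Applying $(*)$ to $0$ and to $k$ shows that $B$ is unbounded.

Fix $i\in B$. The least $j$ with $W_{i,j}\notin I$ is not $0$. It is also not a limit ordinal, by (T1), since for limit $j<\rho$ we have $W_{i,j}=\bigcup_{j'<j}W_{i,j'}$. So we can write this least $j$ as $g(i)+1$. For $i\notin B$ put $g(i)=0$.

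Then $W_{i,g(i)}\in I$ for almost all $i$, while $W_{i,g(i)+1}\notin I$ for all $i\in B$. Now apply $(*)$. ∎

## 5. The covering theorem

**Theorem 5.** *Assume (H). There are families $\mathcal D_\gamma$, for $\gamma<\lambda$, each consisting of at most $\rho$ small subsets of $\gamma$, with the following property. For every small $C\subseteq\lambda$ there is $r:C\to\rho$ such that, for all $\gamma\in C$ and $j<\rho$, the set*

$$\{\beta\in C\cap\gamma:r(\beta)\le j\}$$

*is contained in a member of $\mathcal D_\gamma$.*

*Proof.* Take $g$ from Lemma 4, and fix a box $z$ that is not tame and has $|z_i|\le\kappa_{g(i)}^+$ for all $i$. Well-order each $z_i$ in order type $|z_i|$. Since $\kappa_{g(i)}^+$ is regular and greater than $\rho$, every subset of $z_i$ of size at most $\rho$ is contained in an initial segment of size at most $\kappa_{g(i)}$. We allow $z_i$ itself as an initial segment.

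**Step 1: a sequence of new pullbacks.** By recursion on $\gamma<\lambda$ we choose a set $X^\gamma\subseteq\lambda$ of size at most $\rho$, an unbounded $B^\gamma\subseteq\rho$, a box $z^\gamma$ and a thin ideal $I^\gamma$. Writing

$$w^\gamma_i=F_i(X^\gamma;z_i),$$

we require:

- **(i)** $w^\gamma_i\notin I^\beta$ whenever $\beta<\gamma$ and $i\in B^\gamma$.
- **(ii)** Each $z^\gamma_i$ is an initial segment of $z_i$ that contains $t_i[w^\gamma_i]$.
- **(iii)** $I^\gamma$ captures $z^\gamma$, and $X^\gamma\in I^\gamma$.

At stage $\gamma$, use (T3) to find a thin ideal containing every $I^\beta$ with $\beta<\gamma$. It does not capture $z$, so Lemma 3(a) gives $X^\gamma$ and $B^\gamma$ satisfying (i). Since $|w^\gamma_i|\le\rho$, we can choose $z^\gamma_i$ as in (ii) with $|z^\gamma_i|\le\kappa_{g(i)}$. Since $g$ is tame, some thin ideal captures $z^\gamma$. Adding $X^\gamma$ to each of its generating sets gives $I^\gamma$ as in (iii).

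Since $2^\rho<\lambda$, one set $B$ equals $B^\gamma$ for $\lambda$ many $\gamma$. Conditions (i)–(iii) are preserved when we pass to a subsequence and re-enumerate it in increasing order. So we may assume that $B^\gamma=B$ for all $\gamma<\lambda$.

**Step 2: the families $\mathcal D_\gamma$.** Write $I^\gamma=\bigcup_{m<\rho}\mathcal P(Y^\gamma_m)$ with each $Y^\gamma_m$ small, and put

$$D^\gamma_{i,m}=\{\beta<\gamma:w^\beta_i\subseteq Y^\gamma_m\},\qquad \mathcal D_\gamma=\{D^\gamma_{i,m}:i\in B,\ m<\rho\}.$$

For $i\in B$, the map $\beta\mapsto w^\beta_i$ is one-to-one. Indeed, if $\beta<\beta'$, then $w^\beta_i\in I^\beta$ by (iii), while $w^{\beta'}_i\notin I^\beta$ by (i). Hence

$$|D^\gamma_{i,m}|\le\bigl|[Y^\gamma_m]^{\le\rho}\bigr|<\kappa.$$

**Step 3: covering.** Let $C\subseteq\lambda$ be small. Then $X=\bigcup_{\gamma\in C}X^\gamma$ is small. For $\gamma\in C$ put

$$u^\gamma_i=F_i(X;z^\gamma_i).$$

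By (F2) and (ii), $w^\gamma_i\subseteq u^\gamma_i$ for almost all $i$. By (iii), $u^\gamma_i\in I^\gamma$ for almost all $i$. So we can choose $r(\gamma)<\rho$ such that

$$w^\gamma_i\subseteq u^\gamma_i\in I^\gamma\qquad\text{for all }i\ge r(\gamma). \tag{$**$}$$

Fix $\gamma\in C$ and $j<\rho$. Choose $i\in B$ with $i\ge\max(j,r(\gamma))$, and then choose $m$ with $u^\gamma_i\subseteq Y^\gamma_m$. We show that $D^\gamma_{i,m}$ is the required member of $\mathcal D_\gamma$.

Let $\beta\in C\cap\gamma$ with $r(\beta)\le j$. The sets $z^\beta_i$ and $z^\gamma_i$ are initial segments of the same well-ordering, so $u^\beta_i$ and $u^\gamma_i$ are comparable under inclusion. If $u^\gamma_i\subseteq u^\beta_i$, then $(**)$ gives

$$w^\gamma_i\subseteq u^\gamma_i\subseteq u^\beta_i\in I^\beta,$$

contrary to (i). Therefore

$$w^\beta_i\subseteq u^\beta_i\subseteq u^\gamma_i\subseteq Y^\gamma_m,$$

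which means that $\beta\in D^\gamma_{i,m}$. ∎

**Corollary 6.** *For every limit $\alpha<\lambda$ there is a cofinal $A_\alpha\subseteq\alpha$ of order type $\operatorname{cf}\alpha$ with the following property. If $\gamma<\alpha$ is an element or a limit point of $A_\alpha$, then $A_\alpha\cap\gamma$ is contained in a member of $\mathcal D_\gamma$.*

*Proof.* Let $C$ be a club in $\alpha$ of order type $\operatorname{cf}\alpha$. It is small, because $\kappa$ is singular. Take $r:C\to\rho$ from Theorem 5.

If $\operatorname{cf}\alpha>\rho$, then for some $j<\rho$ the set $A_\alpha=\{\beta\in C:r(\beta)\le j\}$ is cofinal in $\alpha$. Its elements and its limit points below $\alpha$ belong to $C$, so Theorem 5 applies to them.

If $\operatorname{cf}\alpha\le\rho$, let $A_\alpha=C$. For $\gamma\in C$ we have $|C\cap\gamma|<\rho$, so $r$ is bounded on $C\cap\gamma$. Again Theorem 5 applies. ∎

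## 6. Proofs of the main results

**Proof of Theorem A.** Since $\kappa$ is a singular strong limit of cofinality $\rho$, we have $\sigma^\rho<\kappa$ for all $\sigma<\kappa$, and $\kappa^\rho=2^\kappa>\kappa^+$. So (H) holds.

Take the sets $A_\alpha$ from Corollary 6. Let $E_\alpha$ be the closure of $A_\alpha$ in $\alpha$. This is a club in $\alpha$ of order type $\operatorname{cf}\alpha<\kappa$. For limit $\gamma<\lambda$ put

$$\mathcal C_\gamma=\{E_\gamma\}\cup\{E_\alpha\cap\gamma:\gamma<\alpha<\lambda,\ \alpha\text{ limit},\ \gamma\text{ is a limit point of }E_\alpha\}.$$

Each member of $\mathcal C_\gamma$ is a club in $\gamma$ of order type less than $\kappa$. If $E\in\mathcal C_\gamma$ and $\beta<\gamma$ is a limit point of $E$, then $E\cap\beta\in\mathcal C_\beta$ by definition.

It remains to bound $|\mathcal C_\gamma|$. If $\gamma<\alpha$ is a limit point of $E_\alpha$, then it is a limit point of $A_\alpha$, and $E_\alpha\cap\gamma$ is the closure of $A_\alpha\cap\gamma$ in $\gamma$. By Corollary 6, $A_\alpha\cap\gamma$ is a subset of some $D\in\mathcal D_\gamma$. Since $\kappa$ is a strong limit,

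$$|\mathcal C_\gamma|\le1+\sum_{D\in\mathcal D_\gamma}2^{|D|}\le\kappa.$$

Thus $\square^*_\kappa$ holds, and by [Je] there is a special $\kappa^+$-Aronszajn tree. ∎

**Proof of Corollary B.** If $2^\kappa>\kappa^+$, apply Theorem A. Otherwise $\nu=\kappa^+$ satisfies $\nu^{<\nu}=\nu$. By Specker's theorem [Sp], this equality implies that there is a special $\nu^+$-Aronszajn tree. ∎

For Theorem C we recall the definitions. Let $\langle\sigma_i:i<\rho\rangle$ be an increasing sequence of regular cardinals cofinal in $\kappa$. A *scale* of length $\lambda$ is a $<^*$-increasing cofinal sequence $\langle f_\alpha:\alpha<\lambda\rangle$ in $\prod_i\sigma_i$. A point $\alpha$ of cofinality greater than $\rho$ is *good* if there are a cofinal $A\subseteq\alpha$ and $i^*<\rho$ such that $\langle f_\beta(i):\beta\in A\rangle$ is strictly increasing for every $i\ge i^*$. The scale is *good* if all points of cofinality greater than $\rho$ in some club are good.

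**Proof of Theorem C.** The hypothesis is (H). Fix a scale as above. For small $D\subseteq\lambda$ put $f_D(i)=\sup_{\beta\in D}f_\beta(i)$. Then $f_D(i)<\sigma_i$ for almost all $i$. So for each $\gamma<\lambda$ there is $\varphi(\gamma)\in(\gamma,\lambda)$ with $f_D<^*f_{\varphi(\gamma)}$ for all $D\in\mathcal D_\gamma$.

Let $\alpha$ belong to the club of closure points of $\varphi$, with $\tau=\operatorname{cf}\alpha>\rho$. Choose an increasing cofinal sequence $\langle\gamma_\xi:\xi<\tau\rangle$ in $A_\alpha$ with $\varphi(\gamma_\xi)<\gamma_{\xi+1}$. By Corollary 6, the set $\{\gamma_\eta:\eta<\xi\}$ is contained in some $D\in\mathcal D_{\gamma_\xi}$. Both $f_D$ and $f_{\gamma_\xi}$ are $<^*f_{\gamma_{\xi+1}}$. Hence there is $i_\xi<\rho$ such that

$$f_{\gamma_\eta}(i)<f_{\gamma_{\xi+1}}(i)\qquad\text{for all }\eta\le\xi\text{ and all }i\ge i_\xi.$$

Since $\tau>\rho$ is regular, $i_\xi$ has a constant value $i^*$ on an unbounded set $T\subseteq\tau$. The set $\{\gamma_{\xi+1}:\xi\in T\}$ and the index $i^*$ witness that $\alpha$ is good. ∎

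## 7. Concluding remarks

The form $\kappa=\mu^{+\rho}$ is essential in the limit step of Lemma 4. Every limit cardinal in $(\mu,\kappa)$ has cofinality less than $\rho$, and thin ideals are closed under unions of that length. Below $\aleph_{\omega^2}$ there are unboundedly many singular cardinals of cofinality $\omega$, and the step is unavailable. This agrees with [GS] and [Si].

Beyond (H), the strong limit assumption is used only for the final count in the proof of Theorem A. We do not know whether (H) alone gives a $\kappa^+$-Aronszajn tree.
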